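\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}

\title[Restrictions to $C^1$ and Lipschitz submanifolds]
{On restrictions of eigenfunctions to $C^1$ and Lipschitz submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the estimates of Burq, G\'erard and Tzvetkov for restrictions of
eigenfunctions remain valid on $C^1$ submanifolds of any codimension. There is no
loss above the critical exponent, and at most a factor $\la^\e$ is lost otherwise.
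The proof uses a version of H\"ormander's $L^2$ oscillatory integral theorem for
graphs of small slope. We also show that $C^1$ cannot be replaced by Lipschitz.
Every closed manifold of dimension $n\ge4$ contains a Lipschitz submanifold of
codimension two on which the estimates for spectral clusters fail by a fixed power
of the frequency. On the round sphere they fail for spherical harmonics. The
example combines a sawtooth surface with unit vectors coming from class field towers.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a closed smooth Riemannian manifold of dimension $n\ge2$. Put
$P=\sqrt{-\Delta_g}$, and let $E_\la$ be the spectral projection of $P$ onto
$[\la,\la+1)$, so that $E_\la e_\la=e_\la$ if $e_\la$ is an eigenfunction of frequency
$\la$. Burq, G\'erard and Tzvetkov \cite{BGT} found the sharp growth exponents for the
restriction of $E_\la f$ to a smooth submanifold $\Sigma$ of dimension $1\le d\le n-1$.
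In $L^p(\Sigma)$ the exponent is
\begin{equation}\label{sigma}
\sigma(d,p)=\max\Bigl\{\frac{n-1}2-\frac dp,\ \frac{n-1}4-\frac{d-1}{2p}\Bigr\},
\qquad 2\le p\le\infty,
\end{equation}
and the first entry is the larger one exactly when $p$ exceeds
$p_d=\frac{2(d+1)}{n-1}$. We are concerned with how much regularity of $\Sigma$ these
estimates require. Our first result is that one continuous derivative is enough.

\begin{theorem}\label{thm:C1}
Let $\Sigma\subset M$ be a compact $C^1$ submanifold of dimension $d$, and let
$2\le p\le\infty$. If $p>p_d$, then
\begin{equation}\label{BGT}
\|E_\la f\|_{L^p(\Sigma)}\le C\la^{\sigma(d,p)}\|f\|_{L^2(M)},\qquad\la\ge1.
\end{equation}
If $p\le p_d$, then for every $\e>0$
\begin{equation}\label{BGTeps}
\|E_\la f\|_{L^p(\Sigma)}\le C_\e\la^{\sigma(d,p)+\e}\|f\|_{L^2(M)},\qquad\la\ge1.
\end{equation}
\end{theorem}

In particular there is no loss for any $p\ge2$ in codimension three or more. In
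codimension two we have $p_d=2$ and $\sigma(n-2,2)=\frac12$, and there is no loss for
any $p>2$.

Our second result says that Theorem~\ref{thm:C1} is false for Lipschitz submanifolds.
By such a submanifold we mean a finite union of graphs of Lipschitz maps over closed
cubes of $\R^d$, each taken in a smooth coordinate chart. As in the $C^1$ case, the
norms on $\Sigma$ refer to $d$-dimensional Hausdorff measure.

\begin{theorem}\label{thm:Lip}
There is an absolute constant $\eta>0$ with the following property. Every closed
Riemannian manifold of dimension $n\ge4$ contains a Lipschitz submanifold $\Sigma$ of
dimension $n-2$, consisting of a single graph, for which
\begin{equation}\label{fail}
\limsup_{\la\to\infty}\ \la^{-\frac12-\eta}\,\|E_\la\|_{L^2(M)\to L^2(\Sigma)}=\infty .
\end{equation}
\end{theorem}

The condition on the dimension is sharp, and the failure is not confined to the
endpoint $p=2$.

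\begin{corollary}\label{cor:equiv}
For a closed Riemannian manifold of dimension $n\ge3$ the following are equivalent:
\begin{enumerate}
\item[(i)] \eqref{BGT} holds for all $p>2$ on every Lipschitz submanifold of
codimension two;
\item[(ii)] \eqref{BGTeps} holds for $p=2$ and all $\e>0$ on every Lipschitz
submanifold of codimension two;
\item[(iii)] $n=3$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $\Sigma$ has finite measure and $\sigma(n-2,p)\to\frac12$ as $p\to2$, H\"older's
inequality shows that (i) implies (ii). By Theorem~\ref{thm:Lip}, (ii) implies (iii).
If $n=3$ then $\Sigma$ is a curve, and (i) follows from Remark~\ref{rem:curves} below.
\end{proof}

On the round sphere distinct eigenvalues of $P$ differ by at least one, so the range of
each $E_\la$ is trivial or is a single eigenspace. Theorem~\ref{thm:Lip} therefore
gives genuine eigenfunctions there.

\begin{corollary}\label{cor:sphere}
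For $n\ge4$ there are a Lipschitz submanifold $\Sigma\subset S^n$ of codimension two and
$L^2$-normalized spherical harmonics $e_{\la_j}$, with $\la_j\to\infty$, such that
$\|e_{\la_j}\|_{L^2(\Sigma)}\ge\la_j^{\frac12+\eta}$.
\end{corollary}

Let us compare these statements with earlier work. For smooth hypersurfaces the case
$p=2$ goes back to Tataru \cite{Tataru}. The estimates of \cite{BGT} hold for smooth
$\Sigma$ with a logarithmic loss at $p=p_d$ and with none elsewhere. Hu \cite{Hu}
removed the logarithm for hypersurfaces. In codimension two it was removed for special
submanifolds by Chen and Sogge \cite{CS} and by Wang and Zhang \cite{WZ}. Blair
\cite{Blair} treated metrics of limited smoothness, and Galkowski and Smith \cite{GS}
obtained the $L^2$ bounds for the Euclidean resolvent on $C^{1,1}$ hypersurfaces.

For rougher sets, the estimates that we know of use only the size of the set. Taking
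absolute values in the kernel of a smoothed projector gives \eqref{BGT} on any Lipschitz
submanifold when $p>\frac{4d}{n-1}$; see Eswarathasan and Pramanik \cite{EP} for results
of this type on general sets. For $d\ge2$ this threshold is larger than $p_d$. In
Euclidean space the fractal restriction theorem of Du and Zhang \cite{DZ} also applies.
For $d=n-1$ and $p=2$ it gives the exponent $\frac{n-1}{2n}+\e$, whereas
$\sigma(n-1,2)=\frac14$. For general fractal measures the exponents \eqref{sigma} can
fail (see Du \cite{Du}). To our knowledge it was not known whether they hold on all
$C^1$ submanifolds, or whether they can fail on a Lipschitz one.

The proof of Theorem~\ref{thm:C1} follows the $TT^*$ argument of \cite{BGT} up to the
point where H\"ormander's $L^2$ theorem \cite{Hor} is applied. On a $C^1$ submanifold
the phase is only $C^1$ in each variable, and one cannot integrate by parts. We use
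instead an induction on scales over pairs of dual cubes. This way of organizing an
oscillatory integral is familiar from the butterfly algorithm \cite{CDY}, and it is
related to the submultiplicativity of fractal uncertainty constants in \cite{DJ}.

The functions in Theorem~\ref{thm:Lip} are products of a Knapp example in two variables
and an exponential sum in two others. Products of this kind were used by Bourgain
\cite{Bourgain} and Du \cite{Du}. The frequencies of our exponential sum are the unit
vectors behind the recent disproof of Erd\H os' unit distance conjecture
\cite{OpenAI,ABG}. Number fields have also been used to obtain power losses in the
Mizohata--Takeuchi problem \cite{Cairo}. The geometric point here is that a single
Lipschitz graph can stay inside the Knapp slab and still have a fixed proportion of its
area on the peaks of the exponential sum. To do so its tangent planes turn through a
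right angle at arbitrarily small scales, which a $C^1$ submanifold cannot do.

Several questions are left open. Our $\eta$ is very small, and we do not find the sharp
exponent for Lipschitz submanifolds. We obtain a power loss only in codimension two. We
also do not decide whether the factor $\la^\e$ in \eqref{BGTeps} can be dropped.

The plan of the paper is as follows. In \S2 we derive Theorem~\ref{thm:C1} from an $L^2$
estimate for oscillatory integrals on graphs of small slope, and in \S3 we prove that
estimate. In \S4 we construct the submanifold of Theorem~\ref{thm:Lip}, assuming a lemma
on exponential sums. The lemma, which contains all of the arithmetic, is proved in \S5.

\section{Reduction to an $L^2$ estimate on graphs}

The following substitute for H\"ormander's theorem will be proved in the next section.
We write points of $\R^m\times\R^k$ as $X=(x,z)$ and $Y=(y,z')$. For a function
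$\phi(X,Y)$, we denote by $\phi''_{xy}$ the $m\times m$ block of its mixed Hessian
formed with the variables $x$ and $y$.

\begin{theorem}\label{thm:osc}
Given $m,k,B\ge1$ and $\e>0$, there are $\delta>0$ and $C<\infty$ for which the following
holds. Let $\phi\in C^\infty(\R^{m+k}\times\R^{m+k})$ be real, with all derivatives up to
a sufficiently large order $N(m,k)$ bounded by $B$. Let $G_1,G_2:[0,1]^m\to\R^k$ be
$\delta$-Lipschitz, and put $X(x)=(x,G_1(x))$ and $Y(y)=(y,G_2(y))$. Assume that
\begin{equation}\label{nondeg}
\bigl\|\phi''_{xy}(X(x),Y(y))^{-1}\bigr\|\le B,\qquad x,y\in[0,1]^m.
\end{equation}
Then for $\mu\ge1$ the operator
\[
Sf(x)=\int_{[0,1]^m}e^{i\mu\phi(X(x),Y(y))}f(y)\,dy
\]
satisfies $\|Sf\|_{L^2([0,1]^m)}\le C\mu^{-\frac m2+\e}\|f\|_{L^2([0,1]^m)}$.
\end{theorem}

Let us see how this yields Theorem~\ref{thm:C1}. Fix $\e>0$, and let $\delta\le1$ be a
small number which will depend only on $n$ and $\e$. By compactness, we may replace
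$\Sigma$ by an arbitrarily small neighborhood in $\Sigma$ of one of its points. In
suitable geodesic normal coordinates about that point, $\Sigma$ is then part of the graph
of a $\delta$-Lipschitz map $G:\R^d\to\R^{n-d}$ with $G(0)=0$. This is the only use that
we make of the $C^1$ hypothesis. The measure $d\sigma$ on $\Sigma$ is comparable to
Lebesgue measure in the base variable $x\in\R^d$.

Choose $\chi\in\mathcal S(\R)$ with $\chi\ge0$, with $\chi\ge1$ on $[-1,1]$, and with
$\hat\chi$ supported in a small neighborhood of the origin. Expanding in eigenfunctions
gives
\[
\|E_\la(h\,d\sigma)\|_{L^2(M)}^2\le
\bigl\langle\chi(\la-P)(h\,d\sigma),\,h\,d\sigma\bigr\rangle .
\]
Hence the square of the norm in Theorem~\ref{thm:C1} is at most the
$L^{p'}(\Sigma)\to L^p(\Sigma)$ norm of the operator whose kernel is the kernel $K_\la$
of $\chi(\la-P)$. We use the standard description of this kernel, which comes from the
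Hadamard parametrix and stationary phase (see \cite{BGT,SoggeH}). One has
$|K_\la|\lesssim\la^{n-1}$ everywhere. If $d_g=d_g(X,Y)$ is small and at least
$\la^{-1}$, then
\begin{equation}\label{kernel}
K_\la(X,Y)=\la^{n-1}(\la d_g)^{-\frac{n-1}2}\sum_\pm a_\pm(\la,X,Y)\,e^{\pm i\la d_g}+O(1),
\end{equation}
where $|\partial^\alpha_{X,Y}a_\pm|\le C_\alpha d_g^{-|\alpha|}$.

The bounded remainder in \eqref{kernel} is harmless. Using a smooth dyadic partition of
unity, we write what is left as a sum of operators $T_j$ with $1\le2^j\lesssim\la$. The
kernel of $T_0$ is supported where $|X-Y|\le4\la^{-1}$. For $j\ge1$ the kernel of $T_j$
is supported where $2^j\la^{-1}\le|X-Y|\le2^{j+2}\la^{-1}$. The size of the kernels gives
\begin{equation}\label{L1}
\|T_j\|_{L^1(\Sigma)\to L^\infty(\Sigma)}\lesssim\la^{n-1}2^{-j\frac{n-1}2},
\end{equation}
and we claim that
\begin{equation}\label{L2}
\|T_j\|_{L^2(\Sigma)\to L^2(\Sigma)}\lesssim\la^{n-1-d}\,2^{j(\frac{d+2-n}2+\e)}.
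\end{equation}
Granting this, interpolation yields
\[
\|T_j\|_{L^{p'}(\Sigma)\to L^p(\Sigma)}\lesssim
\la^{n-1-\frac{2d}p}\,2^{j(\frac{d+1+2\e}p-\frac{n-1}2)}.
\]
If $p>p_d$ we take $\e$ so small that the exponent of $2^j$ is negative, and summing in
$j$ gives \eqref{BGT}. If $p\le p_d$ the sum is
$O(\la^{\frac{n-1}2-\frac{d-1}p+\e})$, which gives \eqref{BGTeps}.

It remains to verify \eqref{L2}. Schur's test shows, with no use of oscillation, that
\begin{equation}\label{schur}
\|T_j\|_{L^2(\Sigma)\to L^2(\Sigma)}\lesssim\la^{n-1-d}\,2^{j(d-\frac{n-1}2)}.
\end{equation}
This implies \eqref{L2} if $d=1$ or if $j$ is bounded, so assume that $d\ge2$ and that
$j$ is large. Put $s=2^j\la^{-1}$ and tile $\R^d$ by cubes of side $t=cs$, where
$c=c(n)>0$ is small. The kernel of $T_j$ links each cube to $O(1)$ others, so it suffices
to treat one linked pair $Q,Q'$. On the support of the kernel we have $|x-y|\ge s/2$.
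Therefore, after permuting the coordinates,
\begin{equation}\label{sep}
|x_d-y_d|\ge\frac s{4\sqrt d},\qquad x\in Q,\ y\in Q'.
\end{equation}

Let $X_0$ and $Y_0$ be the points of the graph above the lower corners of $Q$ and $Q'$.
Translating to these points and dilating by $t^{-1}$, we obtain two $\delta$-Lipschitz
graphs over $[0,1]^d$. The oscillatory factors become $e^{\pm i\mu\phi}$, where
\[
\mu=\la t=c2^j,\qquad\phi(X,Y)=t^{-1}d_g(X_0+tX,\,Y_0+tY).
\]
Put $Z=t^{-1}(X_0-Y_0)$, so that $|Z|\approx c^{-1}$. Since $d_g^2$ is smooth near the
diagonal and the metric is Euclidean at the origin, $\phi$ is as close as we like in
$C^N$ to $|X-Y+Z|$ on the set $|X|,|Y|\le4\sqrt n$, provided that our piece of $\Sigma$
is small enough. The rescaled amplitude is $\la^{n-1}2^{-j(n-1)/2}$ times a function with
bounded derivatives on this set. Expanding that function in a Fourier series in $(X,Y)$,
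we may replace it by $1$.

Now freeze $x_d$ and $y_d$, and let $x',y'\in\R^{d-1}$ be the other base variables. If
$\omega$ is the unit vector in the direction of $X-Y+Z$ and $\omega'$ consists of its
first $d-1$ entries, then
\[
\partial_{x'}\partial_{y'}|X-Y+Z|=-|X-Y+Z|^{-1}\bigl(I-\omega'\otimes\omega'\bigr).
\]
On the two graphs \eqref{sep} gives $1-|\omega'|^2\ge\omega_d^2\gtrsim1$. The inverse of
this matrix is therefore bounded, and so is the inverse of $\phi''_{x'y'}$. After
multiplying $\phi$ by a cutoff which equals one near the graphs, we may apply
Theorem~\ref{thm:osc} with $m=d-1$, $k=n-d$ and a constant $B$ depending only on $n$.
This fixes $\delta$. We then integrate in $x_d$ and $y_d$ by Minkowski's inequality and
undo the dilation. The norm of the part of $T_j$ linking $Q$ and $Q'$ is seen to be
\[
\lesssim\la^{n-1}2^{-j\frac{n-1}2}\,t^d\,\mu^{-\frac{d-1}2+\e}
\approx\la^{n-1-d}\,2^{j(\frac{d+2-n}2+\e)},
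\]
which is \eqref{L2}.

\begin{remark}\label{rem:curves}
The bounds \eqref{L1} and \eqref{schur} hold on every Lipschitz submanifold. When $d=1$,
\eqref{schur} is \eqref{L2} with $\e=0$. Thus Theorem~\ref{thm:C1} is valid for all
Lipschitz curves.
\end{remark}

\section{Almost orthogonality on dual cubes}

We now prove Theorem~\ref{thm:osc}. Implicit constants in this section depend only on
$m$, $k$ and $B$. We shall use the following elementary form of the large sieve
inequality. If $I\subset\R^m$ is a cube of side $a$ and the points $\omega_\nu\in\R^m$
are $(C'a)^{-1}$-separated, then
\begin{equation}\label{sieve}
\int_I\Bigl|\sum_\nu c_\nu e^{i\omega_\nu\cdot x}\Bigr|^2dx\le C(m,C')\,a^m\sum_\nu|c_\nu|^2 .
\end{equation}
To see this, majorize $\ind_I$ by a nonnegative function whose Fourier transform is
supported in a ball of radius $(2C'a)^{-1}$, and expand the square.

Let $K$ be a large integer and set $\delta=K^{-1}$. For $b\in\{1,K^{-1},K^{-2},\dots\}$,
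divide $[0,1]^m$ into cubes $J$ of side $b$ and put
\[
\cN(b)=\max_J\ \sup_{\|f\|_2=1}\|S(\ind_Jf)\|_{L^2([0,1]^m)}.
\]

\begin{lemma}\label{lem:step}
There is a constant $C_0\ge1$, independent of $K$, such that $\cN(Kb)\le C_0\,\cN(b)$
whenever $K\mu^{-1}\le b\le K^{-2}$.
\end{lemma}

The theorem follows quickly from the lemma. We may assume that $\mu\ge K^4$. Let $b_0$ be
the power of $K$ lying in $[K\mu^{-1},K^2\mu^{-1})$. By the Cauchy--Schwarz inequality,
$\cN(b_0)\le b_0^{m/2}\le K^m\mu^{-m/2}$. At most $\log\mu/\log K$ applications of the
lemma take us from $b_0$ to $K^{-1}$, and the triangle inequality gives
$\cN(1)\le K^m\cN(K^{-1})$. Thus
\[
\cN(1)\le K^{2m}\mu^{-\frac m2+\frac{\log C_0}{\log K}},
\]
and it suffices to choose $K$ with $\log C_0\le\e\log K$.

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Fix a cube $J$ of side $Kb$ with center $y_J$, and put $Y_J=Y(y_J)$. Let $J'$ range over
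its subcubes of side $b$, with centers $y_{J'}$. In the $x$ variable we divide $[0,1]^m$
into cubes $I$ of side $a=\lceil\mu b\rceil^{-1}$. Then
\begin{equation}\label{scales}
\tfrac12\le\mu ab\le1,\qquad a\le K^{-1},\qquad Kb\le K^{-1}.
\end{equation}

Let $x,\bar x\in I$ and $y\in J'$. Write $X=X(x)$, $\bar X=X(\bar x)$ and $Y=Y(y)$, and set
\begin{align*}
u&=(u_1,u_2)=a^{-1}\bigl(x-\bar x,\ K(G_1(x)-G_1(\bar x))\bigr),\\
v&=b^{-1}\bigl(y-y_{J'},\ G_2(y)-G_2(y_J)\bigr).
\end{align*}
Because $G_1$ and $G_2$ are $K^{-1}$-Lipschitz, we have $|u|,|v|\le2\sqrt m$. Moreover,
\begin{equation}\label{XY}
X-\bar X=a\,(u_1,K^{-1}u_2),\qquad Y-Y_J=(y_{J'}-y_J,0)+b\,v .
\end{equation}
Let $\Omega$ be the full mixed Hessian $\phi''_{XY}(\bar X,Y_J)$, and let
$\Omega_0=\phi''_{xy}(\bar X,Y_J)$ be its upper left block. Define $\Psi$ by
\begin{multline}\label{phase}
\mu\phi(X,Y)=\mu\bigl[\phi(X,Y_J)-\phi(\bar X,Y_J)\bigr]+\mu\phi(\bar X,Y)\\
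+\mu\bigl\langle x-\bar x,\ \Omega_0(y_{J'}-y_J)\bigr\rangle+\Psi .
\end{multline}
For fixed $\bar x$ and $J'$, we use \eqref{XY} to regard $\Psi$ as a smooth function of
independent variables $u,v\in\R^{m+k}$.

We claim that $\Psi$ and its derivatives of order at most $N-3$ are $O(1)$ for
$|u|,|v|\le4\sqrt m$. Indeed, applying the fundamental theorem of calculus in each
variable, we find that
\begin{align*}
\Psi={}&\mu aK^{-1}\bigl\langle(0,u_2),\ \Omega\,(y_{J'}-y_J,0)\bigr\rangle
+\mu ab\,\bigl\langle(u_1,K^{-1}u_2),\ \Omega v\bigr\rangle\\
&+\mu\bigl\langle X-\bar X,\ \mathcal E\,(Y-Y_J)\bigr\rangle,
\end{align*}
where
\[
\mathcal E=\int_0^1\!\!\int_0^1
\Bigl[\phi''_{XY}\bigl(\bar X+s(X-\bar X),\,Y_J+t(Y-Y_J)\bigr)-\Omega\Bigr]\,ds\,dt .
\]
Since $|y_{J'}-y_J|\lesssim Kb$, the first two terms are polynomials in $(u,v)$ with
coefficients $O(\mu ab)=O(1)$. The matrix $\mathcal E$ and its derivatives in $(u,v)$ are
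$O(a+Kb)=O(K^{-1})$. The third term and its derivatives are therefore
$O(\mu\cdot a\cdot K^{-1}\cdot Kb)=O(1)$. This proves the claim.

Multiply $e^{i\Psi}$ by a fixed cutoff and expand it in a Fourier series. For
$|u|,|v|\le2\sqrt m$ and some $\kappa=\kappa(m)$ we obtain
\[
e^{i\Psi}=\sum_{\alpha,\beta\in\Z^{m+k}}c_{\alpha\beta}(\bar x,J')\,
e^{i\kappa\alpha\cdot u}e^{i\kappa\beta\cdot v},
\]
with $|c_{\alpha\beta}(\bar x,J')|\le c^*_{\alpha\beta}$ and
$\sum c^*_{\alpha\beta}\lesssim1$. Note that $u$ does not depend on $y$ or $J'$, and that
$v$ does not depend on $x$, $\bar x$ or $I$. Put
$f_{J',\beta}=\ind_{J'}e^{i\kappa\beta\cdot v}f$. By \eqref{phase}, for all
$x,\bar x\in I$,
\[
|S(\ind_Jf)(x)|\le\sum_{\alpha,\beta}\Bigl|\sum_{J'}c_{\alpha\beta}(\bar x,J')\,
e^{i\mu\langle x-\bar x,\,\Omega_0(y_{J'}-y_J)\rangle}\,Sf_{J',\beta}(\bar x)\Bigr| .
\]
By \eqref{nondeg} and \eqref{scales}, the frequencies $\mu\Omega_0(y_{J'}-y_J)$ are
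$(2Ba)^{-1}$-separated. We may thus integrate in $x$ using \eqref{sieve}. Together with
the Cauchy--Schwarz inequality in $(\alpha,\beta)$, this gives
\[
\|S(\ind_Jf)\|^2_{L^2(I)}\lesssim
\sum_{\alpha,\beta}c^*_{\alpha\beta}\,a^m\sum_{J'}|Sf_{J',\beta}(\bar x)|^2 .
\]
The left side is independent of $\bar x$. Averaging over $\bar x\in I$ and summing over
$I$, we conclude that
\[
\|S(\ind_Jf)\|_2^2\lesssim\sum_{\alpha,\beta}c^*_{\alpha\beta}\sum_{J'}\|Sf_{J',\beta}\|_2^2
\lesssim\cN(b)^2\|f\|_2^2 .\qedhere
\]
\end{proof}

\section{Lower bounds on sawtooth submanifolds}

We turn to Theorem~\ref{thm:Lip}. We need solutions of the Helmholtz equation in the
plane which exceed their mean square by a power on a slightly irregular grid.

\begin{lemma}\label{lem:sum}
There are an integer $\Lambda\ge2$ and an infinite set $\mathcal R$ of positive integers
with the following property. Let $r\in\mathcal R$, and put $\ell=\Lambda^r$ and $H=32^r$.
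Then there are an $\ell^{-1}$-separated set $\cA$ of $H$ points on the unit circle, and
numbers
\[
x_{1,\nu},\ x_{2,\nu}\in\bigl[\ell^2+\nu\ell,\ \ell^2+(\nu+\tfrac12)\ell\bigr],
\qquad\nu=0,1,\dots,\ell-1,
\]
such that the function $V(x)=\sum_{\xi\in\cA}e^{i\xi\cdot x}$ satisfies
\begin{equation}\label{peaks}
\ell^{-2}\sum_{\nu,\nu'}|V(x_{1,\nu},x_{2,\nu'})|^2\ge2^{r-1}H .
\end{equation}
\end{lemma}

We defer the proof to \S5. For $r\in\mathcal R$ set
\begin{equation}\label{params}
R=\ell^2,\qquad\la=R^2=\Lambda^{4r}.
\end{equation}
Choose coordinates $(x,z,w)\in\R^2\times\R^2\times\R^{n-4}$ near a point of $M$ so that
$g_{ij}(0)=\delta_{ij}$. If $n=4$, the variable $w$ is to be omitted. Discarding finitely
many $r$, we may assume that everything below takes place in this chart.

We first define $\Sigma$. For $i=1,2$ let
\[
G_{i,r}(y)=\la^{-1}\sum_{\nu=0}^{\ell-1}
\max\Bigl\{0,\ \tfrac\ell4-\bigl|\la y-x_{i,\nu}-\tfrac\ell4\bigr|\Bigr\},\qquad y\in\R .
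\]
This is a sum of tent functions of slope $\pm1$ which do not overlap, and it is supported
in $[R^{-1},2R^{-1}]$. These intervals are disjoint for different $r$, so
$G_i=\sum_{r\in\mathcal R}G_{i,r}$ is $1$-Lipschitz. Write $G(y)=(G_1(y_1),G_2(y_2))$ and
let
\[
\Sigma=\bigl\{(y-G(y),\ G(y),\ w):\ (y,w)\in[-c,c]^{n-2}\bigr\},
\]
with $c>0$ small. In the linear coordinates $(x+z,w,z)$ this is the graph of a
$1$-Lipschitz map over a cube. On the rising side of each tent the quantity
$y_i-G_i(y_i)$ is constant. Consequently, for every $r\in\mathcal R$, $\Sigma$ contains
the $\ell^2$ disjoint flat plates
\begin{equation}\label{plates}
\la^{-1}\Bigl(\{(x_{1,\nu},x_{2,\nu'})\}\times[0,\tfrac\ell4]^2\times[-R,R]^{n-4}\Bigr),
\qquad0\le\nu,\nu'<\ell .
\end{equation}

Next we build approximate eigenfunctions which are large on these plates. In each
dimension, let $\psi$ denote a smooth function which equals one on the cube with sides
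$[-2,2]$ and is supported in the cube with sides $[-3,3]$. Put
\[
U(x,z,w)=V(x)\,\psi(x/R)\,\psi(z/\ell)\,\psi(w/R),\qquad
u(x,z,w)=U(\la x,\la z,\la w).
\]
By \eqref{sieve}, $V$ and its first and second derivatives have mean square $O(H)$ on
$[-3R,3R]^2$. The support of $U$ has volume $O(R^{n-2}\ell^2)=O(R^{n-1})$, and
$(\Delta+1)V=0$. Since $\ell^{-2}=R^{-1}$, it follows that
\[
\sum_{|\alpha|\le2}\|\partial^\alpha U\|_2+R\,\|(\Delta+1)U\|_2\lesssim(HR^{n-1})^{\frac12},
\]
where $\Delta$ is the Euclidean Laplacian. The function $u$ is supported within distance
$O(R/\la)=O(R^{-1})$ of the origin. There the second order coefficients of
$\Delta_g-\Delta$ are $O(R^{-1})$ and the first order ones are $O(1)$. As
$\la^2R^{-1}=\la R$, we deduce that
\begin{equation}\label{quasi}
\|u\|_{L^2(M)}+(\la R)^{-1}\|(\Delta_g+\la^2)u\|_{L^2(M)}\lesssim\Theta,
\qquad\Theta^2=\la^{-n}HR^{n-1}.
\end{equation}
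All of the cutoffs equal one on the plates \eqref{plates}, so \eqref{peaks} gives
\begin{equation}\label{lower}
\|u\|^2_{L^2(\Sigma)}\gtrsim\la^{2-n}\,\ell^2R^{n-4}\cdot2^rH\ell^2
=2^r\la R\,\Theta^2 .
\end{equation}

Finally we pass to spectral clusters. Suppose that for some $0<\tau\le1$
\begin{equation}\label{hyp}
\|E_j\|_{L^2(M)\to L^2(\Sigma)}\le C(1+j)^\tau,\qquad j=0,1,2,\dots,
\end{equation}
and put $m_j=1+(\la R)^{-1}|j^2-\la^2|$. By \eqref{quasi} and the spectral theorem,
$\sum_jm_j^2\|E_ju\|^2_{L^2(M)}\lesssim\Theta^2$. Since $u$ is smooth, the series
$\sum_jE_ju$ converges to $u$ uniformly. Hence \eqref{hyp} and the Cauchy--Schwarz
inequality give
\[
\|u\|^2_{L^2(\Sigma)}\lesssim\Theta^2\sum_j(1+j)^{2\tau}m_j^{-2}.
\]
For $j\le2\la$ we have $m_j\ge1+|j-\la|/R$, and these terms of the sum contribute
$O(\la^{2\tau}R)$. For $j>2\la$ we have $m_j\gtrsim j^2/(\la R)$, and these terms
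contribute $O(\la^{2\tau-1}R^2)=O(\la^{2\tau})$. Comparing with \eqref{lower}, we find
that $2^r\la\lesssim\la^{2\tau}$ for all $r\in\mathcal R$. In view of \eqref{params}, this
forces
\[
\tau\ge\frac12+\frac{\log2}{8\log\Lambda}.
\]
Each $E_j$ has finite rank, so \eqref{hyp} would hold with $\tau=\frac12+\eta$ if the
upper limit in \eqref{fail} were finite. Thus \eqref{fail} is valid with
$\eta=\log2/(9\log\Lambda)$.

\section{Unit vectors from class field towers}

To complete the proof of Theorem~\ref{thm:Lip} we must establish Lemma~\ref{lem:sum}. The
first step produces many unit vectors with a common denominator. This is the
construction of \cite{OpenAI,ABG}, and we include the argument in order to have it in the
form that we need.

\begin{lemma}\label{lem:unit}
There are an integer $Q\ge10$ and totally real number fields $F$, of arbitrarily large
degree $r$, such that the equation $\alpha^2+\beta^2=Q^2$ has at least $32^r$ solutions
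with $\alpha,\beta$ in the ring of integers $\cO_F$.
\end{lemma}

\begin{proof}
We use the Golod--Shafarevich criterion \cite{GoSh} in the following form (see
\cite[\S5]{TV}). Let $F_0$ be a real quadratic field and $\mathcal S$ a finite set of its
prime ideals. Suppose that the class group of $F_0$, divided by the subgroup generated by
$\mathcal S$, has $2$-rank at least $2+2\sqrt{|\mathcal S|+3}$. Then the maximal
unramified $2$-extension of $F_0$ in which $\mathcal S$ and both real places split
completely is infinite.

Let $D$ be a product of twelve distinct primes congruent to $1$ modulo $20$, and let
$F_0=\mathbb Q(\sqrt D)$. The prime $5$ splits in $F_0$, and we take $\mathcal S$ to
consist of the two primes above it. By genus theory the class group has $2$-rank at least
$10$. Its quotient has $2$-rank at least $8$, so the criterion applies. We obtain totally
real fields $F$ of arbitrarily large degree $r$, with discriminant $D^{r/2}$, in which $5$
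splits completely.

The field $L=F(i)$ has discriminant $\Delta_L$ with $|\Delta_L|\le(4D)^r$. By Minkowski's
bound, every ideal class of $L$ contains an integral ideal of norm at most
$|\Delta_L|^{1/2}$. The number of integral ideals of norm at most $T$ is no more than
$T^2\zeta_L(2)\le T^2\zeta(2)^{2r}$. Hence the class number of $L$ is at most $(12D)^r$.

Let a bar denote the nontrivial automorphism of $L$ over $F$. Since $5$ splits completely
in both $F$ and $\mathbb Q(i)$, we have
$5\cO_L=\prod_{j=1}^r\mathfrak p_j\bar{\mathfrak p}_j$ with $2r$ distinct primes. Put
$q=384D$. Among the $(q+1)^r$ ideals $\mathfrak a=\prod_j\mathfrak p_j^{a_j}$ with
$0\le a_j\le q$, at least $32^r$ lie in a single class. Fix one of these,
$\mathfrak b=\prod_j\mathfrak p_j^{b_j}$. For each $\mathfrak a$ in the same class, write
$\mathfrak a\mathfrak b^{-1}=(\zeta)$ and set $\theta=\zeta/\bar\zeta$. Then
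$\theta\bar\theta=1$ and
\[
(\theta)=\prod_j\mathfrak p_j^{a_j-b_j}\,\bar{\mathfrak p}_j^{\,b_j-a_j}.
\]
Thus different ideals $\mathfrak a$ give different numbers $\theta$, and
$5^q\theta\in\cO_L$. The numbers $\alpha=5^q(\theta+\bar\theta)$ and
$\beta=-i\,5^q(\theta-\bar\theta)$ belong to $\cO_F$, determine $\theta$, and satisfy
$\alpha^2+\beta^2=Q^2$ with $Q=2\cdot5^q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sum}]
Let $F$ be one of the fields in Lemma~\ref{lem:unit}, with $r$ large, and regard it as a
subfield of $\R$. Put
\[
A=(10Q)^r,\qquad\Lambda=(10Q)^3,\qquad\ell=\Lambda^r=A^3 .
\]
For $T>0$, let $B_T$ be the set of elements of $\cO_F$ all of whose conjugates have
absolute value at most $T$. Let $\cA$ consist of the vectors $Q^{-1}(\alpha,\beta)$ given
by $H=32^r$ of the solutions in Lemma~\ref{lem:unit}. Since $F$ is totally real, these
$\alpha$ and $\beta$ lie in $B_Q$.

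A nonzero algebraic integer has norm at least one in absolute value. Consequently
\begin{equation}\label{gap}
|\gamma|/Q\ge A^{-1},\qquad0\ne\gamma\in B_{10Q},
\end{equation}
and in particular $\cA$ is $\ell^{-1}$-separated. For the same reason, the image of
$\cO_F$ in $\R^r$ under its real embeddings is $1$-separated in the maximum norm.
Splitting the cube $[-4Q,4Q]^r$ into $4^r$ cubes of side $2Q$, each of which contains at
most $|B_{2Q}|$ lattice points, we see that
\begin{equation}\label{count}
|B_{4Q}|\le(8Q+1)^r\le A,\qquad|B_{4Q}|\le4^r|B_{2Q}| .
\end{equation}

We shall choose the points $x_{i,\nu}$ at random, with a density of Fej\'er type. Let
\[
W(t)=|B_{4Q}|^{-1}\Bigl|\sum_{\gamma\in B_{4Q}}e^{i\gamma t/Q}\Bigr|^2
=\sum_{\gamma\in B_{8Q}}w(\gamma)\,e^{-i\gamma t/Q},
\qquad w(\gamma)=\frac{|B_{4Q}\cap(B_{4Q}+\gamma)|}{|B_{4Q}|}.
\]
Here $0\le w\le1$, $w(0)=1$ and $\sum_\gamma w(\gamma)=|B_{4Q}|\le A$. If
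$\gamma\in B_{2Q}$, then $B_{4Q}\cap(B_{4Q}+\gamma)$ contains $B_{2Q}$, so by
\eqref{count}
\begin{equation}\label{wlower}
w(\gamma)\ge4^{-r},\qquad\gamma\in B_{2Q}.
\end{equation}
Let $I$ be any interval of length $\ell/2$, and let $\gamma\in B_{2Q}$. Integrating term
by term and using \eqref{gap}, we get
\[
\Bigl|\frac1{|I|}\int_IW(t)\,e^{i\gamma t/Q}\,dt-w(\gamma)\Bigr|
\le\frac{2A}{|I|}\sum_{\gamma'}w(\gamma')\le\frac{4A^2}\ell=\frac4A .
\]
The case $\gamma=0$ controls the total mass. Hence the probability measure $\pi_I$ on $I$
with density proportional to $W$ satisfies
\begin{equation}\label{fourier}
\int e^{i\gamma t/Q}\,d\pi_I(t)=w(\gamma)+O(A^{-1}),\qquad\gamma\in B_{2Q},
\end{equation}
with an absolute implicit constant.

Now choose the $2\ell$ numbers $x_{i,\nu}$ independently, giving $x_{i,\nu}$ the law
$\pi_I$ for $I=[\ell^2+\nu\ell,\ell^2+(\nu+\frac12)\ell]$. Expand $|V|^2$ as a sum over
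pairs $Q^{-1}(\alpha,\beta)$, $Q^{-1}(\alpha',\beta')$ in $\cA$. Since $\alpha-\alpha'$
and $\beta-\beta'$ lie in $B_{2Q}$, \eqref{wlower} and \eqref{fourier} give, for all
$\nu$ and $\nu'$,
\begin{align*}
\mathbb E\,|V(x_{1,\nu},x_{2,\nu'})|^2
&=\sum\bigl(w(\alpha-\alpha')\,w(\beta-\beta')+O(A^{-1})\bigr)\\
&\ge H^2\bigl(16^{-r}-O(A^{-1})\bigr).
\end{align*}
As $A\ge100^r$, the right side is at least $\frac12\,16^{-r}H^2=2^{r-1}H$ when $r$ is
large. Averaging over $\nu$ and $\nu'$, we conclude that some choice of the points
satisfies \eqref{peaks}. The lemma follows on taking $\mathcal R$ to be the set of
sufficiently large degrees occurring in Lemma~\ref{lem:unit}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABG} N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar,
J. Tsimerman, V. Wang and M. M. Wood, \emph{Remarks on the disproof of the unit distance
conjecture}, preprint, 2026.

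\bibitem{Blair} M. D. Blair, \emph{$L^q$ bounds on restrictions of spectral clusters to
submanifolds for low regularity metrics}, Anal. PDE \textbf{6} (2013), 1263--1288.

\bibitem{Bourgain} J. Bourgain, \emph{A note on the Schr\"odinger maximal function},
J. Anal. Math. \textbf{130} (2016), 393--396.

\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Restrictions of the
Laplace--Beltrami eigenfunctions to submanifolds}, Duke Math. J. \textbf{138} (2007),
445--486.

\bibitem{Cairo} H. Cairo, I. Gottlieb Fenves, V. Kova\v c, I. Oliveira, D. Zakharov and
R. Zhang, \emph{Power loss for the local Mizohata--Takeuchi estimate on smooth
hypersurfaces}, arXiv:2611.22465.

\bibitem{CDY} E. Cand\`es, L. Demanet and L. Ying, \emph{A fast butterfly algorithm for
the computation of Fourier integral operators}, Multiscale Model. Simul. \textbf{7}
(2009), 1727--1750.

\bibitem{CS} X. Chen and C. D. Sogge, \emph{A few endpoint geodesic restriction estimates
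for eigenfunctions}, Comm. Math. Phys. \textbf{329} (2014), 435--459.

\bibitem{Du} X. Du, \emph{Upper bounds for Fourier decay rates of fractal measures},
J. Lond. Math. Soc. \textbf{102} (2020), 1318--1336.

\bibitem{DZ} X. Du and R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal
function in higher dimensions}, Ann. of Math. \textbf{189} (2019), 837--861.

\bibitem{DJ} S. Dyatlov and L. Jin, \emph{Resonances for open quantum maps and a fractal
uncertainty principle}, Comm. Math. Phys. \textbf{354} (2017), 269--316.

\bibitem{EP} S. Eswarathasan and M. Pramanik, \emph{Restriction of Laplace--Beltrami
eigenfunctions to arbitrary sets on manifolds}, Int. Math. Res. Not. (2022), 1538--1600.

\bibitem{GS} J. Galkowski and H. F. Smith, \emph{Restriction bounds for the free resolvent
and resonances in lossy scattering}, Int. Math. Res. Not. (2015), 7473--7509.

\bibitem{GoSh} E. S. Golod and I. R. Shafarevich, \emph{On the class field tower},
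Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 261--272.

\bibitem{Hor} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$},
Ark. Mat. \textbf{11} (1973), 1--11.

\bibitem{Hu} R. Hu, \emph{$L^p$ norm estimates of eigenfunctions restricted to
submanifolds}, Forum Math. \textbf{21} (2009), 1021--1052.

\bibitem{OpenAI} OpenAI, \emph{Planar point sets with many unit distances}, preprint, 2026.

\bibitem{SoggeH} C. D. Sogge, \emph{Hangzhou lectures on eigenfunctions of the Laplacian},
Ann. of Math. Stud. \textbf{188}, Princeton Univ. Press, 2014.

\bibitem{Tataru} D. Tataru, \emph{On the regularity of boundary traces for the wave
equation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{26} (1998), 185--206.

\bibitem{TV} M. A. Tsfasman and S. G. Vl\u adu\c t, \emph{Infinite global fields and the
generalized Brauer--Siegel theorem}, Mosc. Math. J. \textbf{2} (2002), 329--402.

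\bibitem{WZ} X. Wang and C. Zhang, \emph{Sharp endpoint estimates for eigenfunctions
restricted to submanifolds of codimension $2$}, Adv. Math. \textbf{386} (2021), 107835.

\end{thebibliography}

\end{document}
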